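\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Her}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tch}{\widetilde{\operatorname{ch}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ve}{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[Positive forms on hyperk\"ahler manifolds]
{Positive Characteristic Forms and Higher Bogomolov Inequalities\\
on Hyperk\"ahler Manifolds}
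\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a hyperholomorphic bundle on a hyperk\"ahler manifold, we study the sign of
the characteristic forms at a point. We determine all convergent even
multiplicative classes whose top form is always nonnegative; they are the ones
given by Fourier transforms of P\'olya frequency functions. We deduce that the
top Todd form of any hyperk\"ahler metric is nonnegative and dominates the other
characteristic forms. For stable bundles with invariant discriminant we prove a
Bogomolov inequality in every even degree, and we bound the higher Chern
characters by powers of the discriminant, with constants depending only on the
dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a K\"ahler manifold of complex dimension $d$ with K\"ahler form
$\omega$, and $E$ a Hermite--Einstein bundle of rank $r$ on $X$. By a theorem of
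L\"ubke \cite{Lu}, the form $(2rc_2-(r-1)c_1^2)\wedge\omega^{d-2}$ is nonnegative
at every point; on a compact manifold this integrates to Bogomolov's inequality.
It is an old problem to find analogues of this statement for characteristic
classes of higher degree, and to control these classes by the discriminant.

We treat this problem when $X$ is hyperk\"ahler, of complex dimension $2n$, and
$E$ is hyperholomorphic, i.e.\ its curvature is of type $(1,1)$ for all the
complex structures of $X$. The tangent bundle is of this kind, and by \cite{Ve}
so is every stable bundle on a compact $X$ whose first two Chern classes are
$SU(2)$-invariant.

Our main result is a complete solution of the pointwise problem for even
multiplicative classes. We show that a convergent even series $f$ with $f(0)=1$
has nonnegative top characteristic form, for all hyperholomorphic bundles, if and
only if
$$f(x)=e^{-cx^2}\prod_m(1+t_m^2x^2)^{-1}$$
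with $c\ge0$ and $t_m$ real. The series of the $\widehat A$-class has this shape.
Therefore the top Todd form of every hyperk\"ahler metric is nonnegative, and so
are the forms $\td_{2k}\wedge\omega^{2n-2k}$; they also dominate all other
characteristic forms of the same degree. Neither compactness nor completeness is
needed here.

When $X$ is compact and $E$ is stable with invariant discriminant, we obtain an
inequality for each even Segre class, the first one being Bogomolov's. If $X$ is
irreducible, we also bound every Chern character number of degree $2k$ by the
$k$-th power of the discriminant. The constant is explicit and does not depend on
$X$, on $\omega$ or on the rank.

We do not solve the problem for arbitrary Hermite--Einstein bundles. Nor do we
prove the conjecture that all Chern numbers of an irreducible compact
hyperk\"ahler manifold are positive (see \cite{OSV}). Our classification shows
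that this conjecture is not a special case of a pointwise inequality for
hyperholomorphic bundles.

The question of which characteristic forms inherit a sign from the curvature goes
back to Griffiths \cite{Gr} for positive bundles; the Riemannian analogue for the
Euler form has a negative answer \cite{Ge}. Bounds for the third Chern class of a
stable bundle on a threefold are the subject of conjectures in \cite{DRY} and
\cite{BMT}. For Hermite--Einstein bundles, Diverio \cite{Di} derived the
inequality of L\"ubke from an integral formula for Segre forms, and a version of
that formula is one ingredient below.

The results closest to ours are cohomological. For irreducible compact $X$,
Hitchin and Sawon \cite{HS} proved that $\int_X\td^{1/2}>0$, and Jiang \cite{Ji}
proved that all coefficients of the Riemann--Roch polynomial are positive. Both
proofs use Rozansky--Witten invariants and the wheeling theorem, and thus
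relations which hold only up to exact forms. We show that the integrands
themselves are nonnegative, and recover both theorems. In the last section we use
a $\bar\partial$-closed $(0,2)$-form which for the tangent bundle is the one used
in \cite{HS}. The description of the $\widehat A$-series as a Fourier transform
is due to L\'evy, and was used in index theory by Bismut \cite{Bi}. The converse
part of the main theorem relies on the work of Schoenberg \cite{Sc}, Pickrell
\cite{Pi} and Olshanski and Vershik \cite{OV}.

\section{Background material}

\subsection{Conventions}
Throughout, $(X,g,I,J,K)$ is a hyperk\"ahler manifold of real dimension $4n$,
with $IJ=K$. We put $\omega=g(I\cdot,\cdot)$, define $\omega_J,\omega_K$
similarly, and put $\sigma=\omega_J+i\omega_K$. Types of forms refer to $I$. The
volume form is $\vol=\omega^{2n}/(2n)!$. For a possibly inhomogeneous form
$\eta$, we write its part of degree $4n$ as $\<\eta\>\vol$. A compact $X$ is
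\emph{irreducible} if its holonomy group is $Sp(n)$; then $H^{0,2}(X)$ is spanned
by $\bar\sigma$ and $\chi(\mathcal O_X)=n+1$.

A \emph{quaternionic frame} at a point is an orthonormal basis
$v_j,Iv_j,Jv_j,Kv_j$, where $1\le j\le n$. We denote the dual basis by
$e_j^0,e_j^1,e_j^2,e_j^3$, and put $\phi_j=e_j^0+ie_j^1$ and
$\psi_j=e_j^2+ie_j^3$. Omitting wedge signs, we have
$$\omega=\sum_j(e_j^0e_j^1+e_j^2e_j^3),\qquad
\omega_J=\sum_j(e_j^0e_j^2-e_j^1e_j^3),\qquad \sigma=\sum_j\phi_j\psi_j.$$

\subsection{Invariant two-forms}
A two-form is \emph{invariant} if it is preserved by $I$ and $J$. The real
invariant forms at a point are the forms $\alpha=g(B\cdot,\cdot)$ with $B$ skew
and commuting with $I,J,K$. They form a space of dimension $n(2n+1)$.

We recall their normal form. The operator $IB$ is symmetric, so there is a unit
vector $v$ with $Bv=\lambda Iv$, $\lambda\in\R$. Then $BJv=-\lambda Kv$, and $B$
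preserves the quaternionic line through $v$ and its orthogonal complement. By
induction there is a quaternionic frame in which
\begin{equation}\label{normal}
\alpha=\sum_j\lambda_j(e_j^0e_j^1-e_j^2e_j^3)
=\frac i2\sum_j\lambda_j(\phi_j\bar\phi_j-\psi_j\bar\psi_j).
\end{equation}
Conversely, every such form is invariant. The $j$-th summand has square
$-2\lambda_j^2e_j^0e_j^1e_j^2e_j^3$, and its products with the $j$-th summands of
$\omega$ and $\omega_J$ vanish. Hence
\begin{equation}\label{det}
\<e^{i\alpha+z\omega}\>=\<e^{i\alpha+z\omega_J}\>=\prod_{j=1}^n(z^2+\lambda_j^2).
\end{equation}
In particular, the polynomial function
$$\ve_k(\alpha):=\frac{(-1)^k}{(2k)!}\<\alpha^{2k}e^{\omega}\>$$
is the $k$-th elementary symmetric function of $\lambda_1^2,\dots,\lambda_n^2$,
and so it is nonnegative.

\subsection{Hyperholomorphic bundles}\label{hyp}
Let $\Her_r$ be the space of Hermitian $r\times r$ matrices, with scalar product
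$\tr(AY)$ and an orthonormal basis $(H_s)$. Let $E$ be a Hermitian bundle of rank
$r$ with a unitary connection of curvature $R$, and put $\Theta=\frac i{2\pi}R$.
In a unitary frame we have $\Theta=\sum_s\alpha_sH_s$ with real two-forms
$\alpha_s$. We call $E$ \emph{hyperholomorphic} if the $\alpha_s$ are invariant,
and \emph{projectively hyperholomorphic} if this holds for the trace-free part
$\Theta_0$ of $\Theta$.

Let $X$ be compact and $E$ a holomorphic bundle, slope stable for $\omega$.
Assume that $\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2$ is of type $(2,2)$ for all complex
structures $aI+bJ+cK$. Then the Hermite--Einstein connection of $E$ is
projectively hyperholomorphic \cite[Theorem~2.5 and Section~11]{Ve}.

\subsection{Characteristic forms}
For a power series $f$ with $f(0)=1$ we put $f(E)=\det f(\Theta)$, and denote its
part of degree $2j$ by $f_j(E)$. The $\widehat A$-form corresponds to
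\begin{equation}\label{ahat}
\widehat A(x)=\frac{x/2}{\sinh(x/2)}=\prod_{m\ge1}\Big(1+\frac{x^2}{4\pi^2m^2}\Big)^{-1},
\end{equation}
and the Todd form is $\td(E)=e^{\tr\Theta/2}\widehat A(E)$.

\subsection{The moment problem}\label{mom}
We need the following theorem of Nussbaum \cite{Nu}; see also
\cite[Chapter~14]{Sm}. Let $\ell$ be a linear functional on $\R[a_1,\dots,a_d]$
such that $\ell(p^2)\ge0$ for all $p$ and
$\sum_{s\ge1}\ell(a_j^{2s})^{-1/2s}=\infty$ for all $j$. Then $\ell$ is
integration against a positive measure on $\R^d$.

\subsection{P\'olya series}\label{pol}
A \emph{P\'olya series} is a function of the form
\begin{equation}\label{polya}
f(x)=e^{i\gamma x-cx^2}\prod_{m\ge1}\frac{e^{-it_mx}}{1-it_mx},\qquad
\gamma,t_m\in\R,\quad c\ge0,\quad \sum t_m^2<\infty.
\end{equation}
Apart from the pure exponentials $e^{i\gamma x}$, these are the Fourier transforms
of Schoenberg's P\'olya frequency functions \cite{Sc}. If $f$ is even, its poles
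are symmetric, so the nonzero $t_m$ come in opposite pairs and $\gamma=0$. Thus
the even P\'olya series are the functions $e^{-cx^2}\prod_m(1+t_m^2x^2)^{-1}$.

The following is proved in \cite{Pi} and \cite[Section~2]{OV}. Let
$f:\R\to\C$ be continuous, and assume that for every $r$ the function
$Y\mapsto\det f(Y)$ is the Fourier transform of a probability measure on
$\Her_r$. Then $f$ is a P\'olya series.

\section{Positive multiplicative classes}

This section contains the classification of the even multiplicative classes with
nonnegative forms. Both implications rest on one formula, which writes a
characteristic form as an average of the expressions \eqref{det}.

\subsection{Notation}
We work at one point of $X$. A \emph{curvature tensor} of rank $r$ is a sum
$\Theta=\sum_s\alpha_sH_s$ with real invariant forms $\alpha_s$. For
$A\in\Her_r$ we put $\alpha_A=\tr(A\Theta)$; this is a real invariant form,
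linear in $A$.

Let $\Phi$ be a formal power series on $\Her_r$, with homogeneous parts $\Phi_j$.
There is a unique linear functional $\ell_\Phi$ on the polynomials in $A$ such that
\begin{equation}\label{ell}
\Phi_j(Y)=\ell_\Phi\big((i\tr(AY))^j/j!\big)\qquad\text{for all }j.
\end{equation}
If $\Phi$ is the Taylor series of $\int e^{i\tr(AY)}d\mu(A)$, for a measure $\mu$
with finite moments, then $\ell_\Phi$ is integration against $\mu$.

\subsection{An integral formula}

\begin{Proposition}\label{formula}
For every curvature tensor $\Theta$ and every $\Phi$ we have
$$\<\Phi_{2k}(\Theta)e^\omega\>=\ell_\Phi\big(\ve_k(\alpha_A)\big).$$
\end{Proposition}
\begin{proof}
Equation \eqref{ell} is a polynomial identity in the coordinates of $Y$. As
two-forms commute, we may substitute the $\alpha_s$ for these coordinates. Then
multiply by $e^\omega$ and take the top degree part.
\end{proof}

\begin{Lemma}\label{measure}
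Let $f$ be a P\'olya series. Then $\det f(Y)$ is the Fourier transform of a
probability measure $\mu$ on $\Her_r$ with finite moments. If infinitely many
$t_m$ are nonzero, then $\mu$ has a density.
\end{Lemma}
\begin{proof}
This is the easy converse of the theorem in \ref{pol}. Let $v_1,v_2,\dots$ be
independent random vectors in $\C^r$ with density $\pi^{-r}e^{-|v|^2}$.
Diagonalizing $Y$, we see that the expectation of $e^{itv_m^*Yv_m}$ is
$\det(1-itY)^{-1}$. Let $G$ be a further independent Gaussian matrix with Fourier
transform $e^{i\gamma\tr Y-c\tr Y^2}$, and put
$$A=G+\sum_mt_m(v_mv_m^*-1).$$
The terms of the series are independent with mean zero, and $\sum t_m^2<\infty$.
By the Marcinkiewicz--Zygmund inequality it converges in $L^p$ for all finite
$p$. The law $\mu$ of $A$ has the required Fourier transform.

For the last claim we may assume that $t_1,\dots,t_r$ are nonzero. The polynomial
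map $(v_1,\dots,v_r)\mapsto\sum_{m\le r}t_mv_mv_m^*$ is a submersion wherever the
$v_m$ form a basis, hence almost everywhere. So this sum has a density, and adding
an independent random matrix preserves that property.
\end{proof}

\begin{Corollary}\label{suff}
Let $f$ be a P\'olya series and $\Phi(Y)=\det f(Y)$. Then
$\<\Phi_{2k}(\Theta)e^\omega\>\ge0$ for every curvature tensor $\Theta$ and every $k$.
\end{Corollary}
\begin{proof}
By Proposition~\ref{formula} and Lemma~\ref{measure}, this number is the integral
of the nonnegative function $\ve_k(\alpha_A)$ against $\mu$.
\end{proof}

\subsection{The classification}

\begin{Theorem}\label{main}
Let $f$ be an even real power series with positive radius of convergence and
$f(0)=1$. The following are equivalent.
\begin{enumerate}
\item For every hyperholomorphic bundle $E$ on every hyperk\"ahler manifold, the
top degree part of $f(E)$ is nonnegative at every point.
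\item For every such $E$ and $0\le k\le n$, the form
$f_{2k}(E)\wedge\omega^{2n-2k}$ is nonnegative at every point.
\item $f(x)=e^{-cx^2}\prod_m(1+t_m^2x^2)^{-1}$, with $c\ge0$, $t_m\in\R$ and
$\sum t_m^2<\infty$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Corollary~\ref{suff} shows that (3) implies (2), and (1) is the case $k=n$ of (2).
That (1) implies (3) is the content of Lemmas~\ref{enough} and~\ref{squares}.
\end{proof}

In the rest of the section $f$ is as in the theorem, and $\ell_r$ is the
functional of the series $\det f(Y)$ on $\Her_r$. Since $f$ is real and even,
$\ell_r$ is real and vanishes in odd degrees. Since $f$ converges, Cauchy's
estimates give
\begin{equation}\label{growth}
|\ell_r(a^{2s})|\le C^s(2s)!
\end{equation}
for each coordinate $a$ on $\Her_r$, with $C$ independent of $s$.

\begin{Lemma}\label{enough}
Condition \textup{(3)} holds as soon as $\ell_r(p^2)\ge0$ for all $r$ and all real
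polynomials $p$ on $\Her_r$.
\end{Lemma}
\begin{proof}
By \eqref{growth} and \ref{mom}, the functional $\ell_r$ is given by a probability
measure $\mu_r$. Again by \eqref{growth}, $\mu_r$ has an exponential moment. So
its Fourier transform $\widehat\mu_r$ is real analytic on $\Her_r$, and equals
$\det f(Y)$ near $0$. In particular $\widehat\mu_1$ continues $f$ analytically to
$\R$. The identity $\widehat\mu_r(Y)=\det\widehat\mu_1(Y)$ then holds on all of
$\Her_r$ by analyticity. By \ref{pol}, $f$ is an even P\'olya series.
\end{proof}

To verify the hypothesis of Lemma~\ref{enough} we need enough bundles. We
construct them by Ward's method \cite{Wa}, \cite{MS}.

\begin{Lemma}\label{real}
Every curvature tensor at $0\in\HH^n$ is the value of $\Theta$ for a
hyperholomorphic bundle on a neighbourhood of $0$.
\end{Lemma}
\begin{proof}
Choose coordinates $z_j,w_j$ with $dz_j=\phi_j$ and $dw_j=\psi_j$. Then
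$J\partial_{\bar z_j}=\partial_{w_j}$ and $J\partial_{\bar w_j}=-\partial_{z_j}$.
For $\zeta\in\C$, the functions $u=z+\zeta\bar w$ and $v=w-\zeta\bar z$ are thus
killed by all the fields $D=P+\zeta JP$, with $P$ constant of type $(0,1)$.

Let $q$ be a complex quadratic form in $2n$ variables with values in $r\times r$
matrices, and put $G=1+\zeta^{-1}q(u,v)$ for $|\zeta|=1$. At points $x$ near $0$
this loop is close to $1$. By the inverse function theorem in the algebra of
absolutely convergent Fourier series, it has a unique factorization
$$G=G_-hG_+,$$
smooth in $x$. Here $h$ is independent of $\zeta$, the factor $G_+$ is holomorphic
and invertible inside the circle with $G_+(0)=1$, and $G_-$ is so outside the
circle with $G_-(\infty)=1$. From $DG=0$ we get
$$(G_-h)^{-1}D(G_-h)=-(DG_+)G_+^{-1}.$$
The right hand side involves only positive powers of $\zeta$. The left hand side
involves only powers $\le1$, and its coefficient of $\zeta$ is $h^{-1}(JP)h$.
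Therefore $\nabla_DG_+=0$ for the connection $\nabla=d+h^{-1}\partial h$.

It follows that the curvature $R$ of $\nabla$ satisfies
$R(P+\zeta JP,P'+\zeta JP')=0$ for all $P,P',\zeta$. The coefficients of $1$ and
$\zeta^2$ show that $R$ is of type $(1,1)$, and then the coefficient of $\zeta$
shows that it is preserved by $J$. We have $h=1+h_q+O(|x|^4)$, where $h_q$ is the
coefficient of $\zeta$ in $q(u,v)$. So $R(0)=\bar\partial\partial h_q$.

Let $q$ be scalar, with associated symmetric bilinear form $b$. Then
$h_q=2b((z,w),(\bar w,-\bar z))$. Hence
$q\mapsto\frac i{2\pi}\bar\partial\partial h_q$ is an injective map to the complex
invariant forms. It is bijective, because both spaces have dimension $n(2n+1)$.
Consider the involution $G^\star(\zeta)=G(-1/\bar\zeta)^*$. As $u^\star=-v/\zeta$
and $v^\star=u/\zeta$, it preserves the space of functions $\zeta^{-1}q(u,v)$, and
it replaces $h_q$ by its conjugate. Thus, if $q$ corresponds to a real invariant
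form, then $\zeta^{-1}q(u,v)$ is fixed by $\star$.

Given $\Theta=\sum\alpha_sH_s$, let $q_s$ correspond to $\alpha_s$ and take
$q=\sum q_sH_s$. Then $G^\star=G$, and uniqueness of the factorization gives
$h^*=h$. So $h$ is a Hermitian metric near $0$, and $\nabla$ is its Chern
connection. This connection is hyperholomorphic and has the prescribed curvature
at $0$.
\end{proof}

The next statement is known (see \cite{HMV}); we include a short proof.

\begin{Lemma}\label{pencil}
For every real polynomial $p$ there is a real symmetric matrix $M$ of affine
linear functions with $\det M=\pm2p$.
\end{Lemma}
\begin{proof}
A monomial $a_1\cdots a_d$ is the upper right entry of the inverse of the unipotent
bidiagonal matrix with superdiagonal $-a_1,\dots,-a_d$. Taking block sums, we
write $p=y^TU^{-1}y'$ with constant vectors $y,y'$ and a unipotent triangular
matrix $U$ of affine linear functions. By the Schur complement formula,
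$$M=\begin{pmatrix}0&y^T&y'^T\\ y&0&U^T\\ y'&U&0\end{pmatrix}$$
has determinant $\pm2y^TU^{-1}y'$.
\end{proof}

The proof of Theorem~\ref{main} is completed by the following lemma.

\begin{Lemma}\label{squares}
If $f$ satisfies \textup{(1)}, then $\ell_r(p^2)\ge0$ for all $r$ and all real $p$.
\end{Lemma}
\begin{proof}
First step. Let $M(t,A)$ be a real symmetric $n\times n$ matrix depending
linearly on $(t,A)\in\R\oplus\Her_r$. We claim that
\begin{equation}\label{test}
(\ell_1\otimes\ell_r)\big((\det M)^2\big)\ge0.
\end{equation}
On $\HH^n$ consider the form $\sum_{j,l}M_{jl}(e_j^0e_l^1-e_j^2e_l^3)$.
Diagonalizing $M$ by an orthogonal matrix puts it in the shape \eqref{normal}. So
it is invariant, and $\ve_n$ takes the value $(\det M)^2$ on it. We write it as
$t\beta+\tr(A\Theta)$, with curvature tensors $\beta$ and $\Theta$ of ranks $1$
and $r$. By Lemma~\ref{real} these come from hyperholomorphic bundles $L$ and $E$.
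As in Proposition~\ref{formula}, the left hand side of \eqref{test} is the value
at $0$ of $\<f(L)f(E)\>=\<f(L\oplus E)\>$. The claim follows from (1).

Second step. Put $m_s=\ell_1(t^{2s})$. Taking $M$ to be $t$ times the identity
gives $m_s\ge0$. Now take $r=1$, with coordinate $a$, and a diagonal $M$ with
determinant $(ta)^{s-1}(t-a)(t+a)$. This gives
$$m_{s-1}m_{s+1}\ge m_s^2\qquad(s\ge1).$$
If $m_1=0$, then $m_s=0$ for all $s\ge1$ by induction; so $f=1$ and
$\ell_r(p^2)=p(0)^2$. Otherwise all $m_s$ are positive, and the ratios
$\tau_s=m_{s+1}/m_s$ are nondecreasing. For every $N$ we then have
\begin{equation}\label{ratio}
\liminf_{s\to\infty}\tau_{s+N}/\tau_s=1.
\end{equation}
Indeed, otherwise $\tau_s$ would grow exponentially and $\log m_s$ at least
quadratically, contradicting \eqref{growth}.

Third step. Let $M$ be the matrix given by Lemma~\ref{pencil} for $p$, and let $N$
be its size. Multiply its constant part by $\epsilon t$, and add $s$ diagonal
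entries equal to $t$. The resulting linear matrix has determinant
$\pm2t^s(\epsilon t)^Np(A/\epsilon t)$. Let $Q_j$ be the part of degree $2j$ of
$p^2$. Since $\ell_r$ vanishes in odd degrees, \eqref{test} gives
$$\sum_{j=0}^N\frac{m_{s+N-j}}{m_s}\,\epsilon^{2(N-j)}\ell_r(Q_j)\ge0.$$
Take $\epsilon^2=1/\tau_s$, and let $s\to\infty$ along a sequence realizing
\eqref{ratio}. The coefficient of each $\ell_r(Q_j)$ tends to $1$, and we obtain
$\ell_r(p^2)\ge0$.
\end{proof}

\begin{Remark}
P\'olya series have no zeros. Hence condition (1) fails for $x/\tanh x$ and
$x/\tan x$, which give the $L$-class with its two sign conventions. It also fails
for $1-x^2$, which gives the total Chern class of $E\oplus E^\vee$. In particular,
there are hyperholomorphic bundles with symplectic structure group whose form
$c_{2n}$ is negative at some point.
\end{Remark}

\section{The Todd form}

We now apply the integral formula to the Levi-Civita connection. We first show
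that the $\widehat A$-form of a hyperholomorphic bundle controls all its other
characteristic forms.

\begin{Proposition}\label{dom}
Let $f$ be a P\'olya series with infinitely many nonzero $t_m$, and $P$ an
invariant homogeneous polynomial of degree $2k$ on $\Her_r$. There is a constant
$C$, depending only on $f$ and $P$, such that
$$|\<P(\Theta)e^\omega\>|\le C\,\<f_{2k}(E)e^\omega\>$$
at every point, for every hyperholomorphic bundle $E$ of rank $r$.
\end{Proposition}
\begin{proof}
The measure $\mu$ of Lemma~\ref{measure} has a density. So $p\mapsto\int|p|\,d\mu$
is a norm on the finite dimensional space of homogeneous polynomials of degree
$2k$, and $|\ell_P(p)|\le C\int|p|\,d\mu$ for some $C$. Apply this to the
nonnegative polynomial $p(A)=\ve_k(\alpha_A)$, and use Proposition~\ref{formula}
on both sides.
\end{proof}

\begin{Theorem}\label{todd}
Let $X$ be any hyperk\"ahler manifold, and $\td$ the Todd form of its Levi-Civita
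connection. Let $l\ge1$ and $0\le k\le n$ be integers.
\begin{enumerate}
\item The form $(\td^{l/2})_{2k}\wedge\omega^{2n-2k}$ is nonnegative at every point.
\item For every Chern monomial $P$ of degree $4k$ there is a constant $C$,
depending only on $n$, $l$ and $P$, such that
$$\pm P\wedge\omega^{2n-2k}\le C\,(\td^{l/2})_{2k}\wedge\omega^{2n-2k}.$$
\item At a point where the form in \textup{(1)} vanishes, all characteristic forms
of $T_X$ of degree at least $4k$ vanish.
\end{enumerate}
\end{Theorem}
\begin{proof}
The curvature of $T_X$ takes values in $\mathfrak{sp}(n)$. By the pair symmetry of
the Riemann tensor, $T_X$ is therefore hyperholomorphic. Also $\tr\Theta^j=0$ for
odd $j$, so $\det(1-it\Theta)=\det(1+t^2\Theta^2)^{1/2}$ and
$\td=\widehat A(T_X)$. By \eqref{ahat} we get $\td^{l/2}=f(T_X)$, where $f$ is the
P\'olya series with $\gamma=c=0$ in which each number $1/(2\pi m)$ occurs $l$
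times as a parameter. Now (1) follows from Corollary~\ref{suff}, and (2) from
Proposition~\ref{dom}.

At a point as in (3), the nonnegative polynomial $\ve_k(\alpha_A)$ has integral
zero against a measure with a density, so it vanishes identically. Thus for each
$A$ fewer than $k$ of the $\lambda_j$ are nonzero, and $\alpha_A^{2k}=0$. By
polarization, every product of $2k$ of the forms $\alpha_s$ is zero.
\end{proof}

\begin{Remark}
Let $X$ be compact and irreducible. As $\int_X\td=n+1$, the form $\td_{2n}$ is
nonzero somewhere. By (3), all the forms in (1) are positive there, so their
integrals are positive. For $l=1$ and $k=n$ this is the inequality of \cite{HS}.
For $l=2$ it is the positivity of the coefficients of the Riemann--Roch polynomial
proved in \cite{Ji}.
\end{Remark}

\section{Higher Bogomolov inequalities}

From here on $E$ is projectively hyperholomorphic of rank $r$. By \ref{hyp} this
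includes all stable bundles with invariant discriminant on a compact $X$. We prove
an inequality for each even Segre class, and then bound the Chern characters by
the discriminant.

\subsection{Segre classes}

\begin{Definition}
We put
$$\widetilde c(E)=\det(1+\Theta_0),\qquad \widetilde s(E)=\widetilde c(E)^{-1},
\qquad \tch(E)=\tr e^{\Theta_0}.$$
These forms represent the Chern class, the Segre class and the Chern character of
the formal twist $E\otimes(\det E)^{-1/r}$. In particular
$\widetilde c_2(E)=-\tch_2(E)$ represents $\Delta(E)/2r$.
\end{Definition}

\begin{Theorem}\label{segre}
For $1\le k\le n$, the form $(-1)^k\,\widetilde s_{2k}(E)\wedge\omega^{2n-2k}$ is
nonnegative at every point.
\end{Theorem}
\begin{proof}
Apply Corollary~\ref{suff} to the curvature tensor $\Theta_0$ and the series
$e^{-ix}/(1-ix)$. As $\tr\Theta_0=0$, the resulting form is
$\det(1-i\Theta_0)^{-1}$, whose part of degree $4k$ is $(-1)^k\widetilde s_{2k}(E)$.
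\end{proof}

For $k=1$ this is the inequality of L\"ubke. For $k=2$ and $k=3$ it says that
$$\widetilde c_2^{\,2}-\widetilde c_4\qquad\text{and}\qquad
\widetilde c_2^{\,3}-2\widetilde c_2\widetilde c_4-\widetilde c_3^{\,2}+\widetilde c_6$$
are nonnegative against the complementary power of $\omega$.

\subsection{Bounds by the discriminant}
Assume that $X$ is compact and irreducible, and put
$$\delta(E)=\frac{2n-1}{r}\cdot
\frac{\int_X\Delta(E)\,\omega^{2n-2}}{\int_X\omega^{2n}}.$$

\begin{Theorem}\label{upper}
Let $m_1,\dots,m_l\ge2$ be integers with sum $2k\le2n$. Then
$$m_1!\cdots m_l!\,\Big|\int_X\tch_{m_1}(E)\cdots\tch_{m_l}(E)\,e^\omega\Big|
\le\Big((2k)!\binom nk\Big)^2\delta(E)^k\int_Xe^\omega.$$
\end{Theorem}
\begin{proof}
Integrate the inequality of Lemma~\ref{point} below and apply Lemma~\ref{rho}.
\end{proof}

Write $\Theta_0=\sum\alpha_sH_s$ with $\alpha_s=g(B_s\cdot,\cdot)$, and put
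$\rho=-\sum_sB_s^2$. This endomorphism of the real tangent bundle does not depend
on the unitary frame of $E$. It is symmetric and nonnegative, and it commutes with
$I,J,K$. At each point there is thus a quaternionic frame in which $\rho$ acts on
the $j$-th line by a scalar $\rho_j\ge0$. Let $e_k(\rho)$ be the $k$-th elementary
symmetric function of $\rho_1,\dots,\rho_n$.

\begin{Lemma}\label{rho}
We have $\int_Xe_k(\rho)\,\vol=\binom nk\delta(E)^k\int_X\vol$.
\end{Lemma}
\begin{proof}
We follow the argument of \cite{HS} for the tangent bundle. Let
$\theta=\bar\sigma(\rho\cdot,\cdot)=\sum_j\rho_j\bar\phi_j\bar\psi_j$. Let
$\Lambda$ be contraction with the holomorphic bivector dual to $\sigma$,
normalized by $\Lambda(\phi_j\psi_j)=1$. For $\alpha=g(B\cdot,\cdot)$ as in
\eqref{normal} we find
$$\Lambda(\alpha^2)=-\tfrac12\sum_j\lambda_j^2\bar\phi_j\bar\psi_j
=\tfrac12\bar\sigma(B^2\cdot,\cdot).$$
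Hence $\theta=-2\Lambda(\tr\Theta_0^2)$, and $\bar\partial\theta=0$. So $\theta$
is Dolbeault cohomologous to $\delta\bar\sigma$ for a constant $\delta$, and
$$\int_X\sigma^n\theta^k\bar\sigma^{n-k}=\delta^k\int_X\sigma^n\bar\sigma^n.$$
Now $\binom nk\theta^k\bar\sigma^{n-k}=e_k(\rho)\bar\sigma^n$, and
$\sigma^n\bar\sigma^n$ is a nonzero constant multiple of $\vol$. This proves the
formula with $\delta$ in place of $\delta(E)$. Finally
$e_1(\rho)=\sum_s\ve_1(\alpha_s)=-\<\tch_2(E)e^\omega\>$, so the case $k=1$ shows
that $\delta=\delta(E)$.
\end{proof}

\begin{Lemma}\label{point}
Let $\eta=\tr(\Theta_0^{m_1})\cdots\tr(\Theta_0^{m_l})$, with $m_1,\dots,m_l$ as in
Theorem~\ref{upper}. Then
$|\<\eta e^\omega\>|\le((2k)!)^2\binom nke_k(\rho)$ at every point.
\end{Lemma}
\begin{proof}
Take a quaternionic frame which diagonalizes $\rho$, and put
$\xi_{2j-1}=\phi_j/\sqrt2$ and $\xi_{2j}=\psi_j/\sqrt2$. Write
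$\Theta_0=i\sum_{b,c}\Theta_{bc}\,\xi_b\bar\xi_c$ with matrices $\Theta_{bc}$. The
coefficients of $\alpha_s$ in the basis $i\xi_b\bar\xi_c$ are the entries of the
Hermitian operator $-IB_s$ in the unitary basis $v_j,Jv_j$. Therefore the
Hilbert--Schmidt norms satisfy
\begin{equation}\label{HS}
\sum_b\|\Theta_{bc}\|^2=\rho_j\qquad\text{for }c\in\{2j-1,2j\}.
\end{equation}

By \eqref{det} and polarization, $\<\eta e^\omega\>=\<\eta e^{\omega_J}\>$. For
$S\subset\{1,\dots,n\}$ put $\xi_S=\prod_{j\in S}\xi_{2j-1}\xi_{2j}$. Then
$$e^{\omega_J}=e^{\sigma/2}e^{\bar\sigma/2}=\sum_{S,T}\xi_S\bar\xi_T,$$
and the term of top degree is $\vol$. It follows that $\<\eta e^{\omega_J}\>$ is
the sum, over all subsets $S,T$ with $k$ elements, of the coefficients of
$\xi_S\bar\xi_T$ in $\eta$.

Each such coefficient is a sum of $((2k)!)^2$ terms. Up to sign, each term is a
product of traces involving $2k$ matrices $\Theta_{bc}$ in all, in which $c$ takes
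each of the values $2j-1$ and $2j$, for $j\in T$, exactly once. The trace of a
product of at least two matrices is bounded by the product of their
Hilbert--Schmidt norms. By \eqref{HS}, each term is thus at most
$\prod_{j\in T}\rho_j$ in absolute value. Summing over $S$ and $T$ gives the result.
\end{proof}

\end{document}
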